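\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{Regularity of the free boundary near the fixed boundary for the porous medium equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the porous medium equation in smooth bounded domains with zero Dirichlet data and arbitrary bounded, nonnegative, compactly supported initial data. We prove that in a fixed neighborhood of the boundary, and for all times, the free boundary is smooth and has bounded speed. It meets the fixed boundary tangentially, as a $C^1$ graph, and this graph is not $C^{1,\alpha}$ for any $\alpha>0$ at contact points that move with finite speed.
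\end{abstract}

\section{Introduction}

Let $\om\subset\R^n$, $n\ge2$, be a smooth bounded domain and let $m>1$. We consider the porous medium equation
\be\label{eq:main}
\pa_tu=\Delta u^m\quad\mbox{in }\om\times(0,\infty),\qquad u=0\quad\mbox{on }\pa\om\times(0,\infty),
\ee
with initial data
\be\label{eq:data}
u(\cdot,0)=u_0\in L^\infty(\om),\qquad u_0\ge0,\qquad u_0\not\equiv0,\qquad \operatorname{supp}u_0\Subset\om .
\ee
There is a unique weak solution, with $u\in C([0,\infty);L^1(\om))$ and $u^m\in L^2_{loc}([0,\infty);H^1_0(\om))$; see V\'azquez \cite{Vaz}. We write $d(x)=\operatorname{dist}(x,\pa\om)$ and $\om_\delta=\{x\in\om:d(x)<\delta\}$, and we let $\nu$ be the inner unit normal of $\pa\om$. The pressure and the arrival time are
\[
v=\frac m{m-1}u^{m-1},\qquad T(x)=\inf\{t>0:u(x,t)>0\}.
\]

The function $U=u^m$ solves $\pa_tU^p=\Delta U$ with $p=1/m$. For $p>1$ this is the fast diffusion equation. Its solutions are comparable to $d$ until they become extinct, and Jin-Xiong \cite{JX} established their optimal boundary regularity, answering a question of Berryman-Holland \cite{BH}. For \eqref{eq:main}, Aronson-Peletier \cite{AP} showed that $u^m$ is comparable to $d$ after a finite time $T^*$, and Jin-Ros-Oton-Xiong \cite{JRX} proved that $u^m(\cdot,t)\in C^{2+1/m}(\overline\om)$ for $t>T^*$. Both theorems start from the two-sided bound $u^m\asymp d$.

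Before $T^*$ this bound fails. The solution has a free boundary, which reaches $\pa\om$ and then travels along it. The question is what happens where the two boundaries meet.

Away from $\pa\om$, Caffarelli-Friedman \cite{CF} proved that the free boundary is H\"older continuous. Singularities do occur: fronts collide, and holes close with infinite speed, as in the focusing solution of Aronson-Graveleau \cite{AG}. Higher regularity is known under assumptions of nondegeneracy, flatness or monotonicity; see Caffarelli-V\'azquez-Wolanski \cite{CVW}, Caffarelli-Wolanski \cite{CW}, Daskalopoulos-Hamilton \cite{DH}, Koch \cite{Koch}, Kienzler-Koch-V\'azquez \cite{KKV} and Liu-Wang-Zhou \cite{LWZ}. Free boundaries that run along a Dirichlet wall appear in the work on tubes by V\'azquez \cite{VazT} and Audrito-G\'arriz-Quir\'os \cite{AGQ}, and in the formal and numerical study of Bowen-King-Witelski \cite{BKW}. We know of no regularity result at the contact points of general solutions. For obstacle problems the corresponding theory is due to Shahgholian-Uraltseva \cite{SU} and Apushkinskaya-Shahgholian-Uraltseva \cite{ASU}. It relies on quadratic growth and nondegeneracy, which fix the scaling. Equation \eqref{eq:main} has a two-parameter scaling group, and the speed of its fronts may tend to zero or to infinity.

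In this paper we show that the free boundary has no singularities near $\pa\om$, and we determine its regularity at the contact points. No convexity of $\om$ and no nondegeneracy of $u_0$ are assumed.

\begin{thm}\label{thm:main}
Let $u$ be the solution of \eqref{eq:main}-\eqref{eq:data}. There exist $\delta>0$, $C>0$ and a modulus of continuity $\omega$ such that the following hold.
\begin{itemize}
\item[(a)] $T\in C^\infty(\om_\delta)$. In $\om_\delta\times(0,\infty)$ the pressure is $C^\infty$ up to the free boundary $\{t=T(x)\}$, and $0<|\nabla v|\le C$ on the free boundary.
\item[(b)] There is a continuous $f:\pa\om\times(0,\infty)\to[0,\delta]$ such that, for $\xi\in\pa\om$ and $0<h<\delta$,
\[
u(\xi+h\nu(\xi),t)>0\quad\mbox{if and only if}\quad h>f(\xi,t).
\]
For every $t$, the function $f(\cdot,t)$ is $C^1$ on $\{f(\cdot,t)<\delta\}$, and there
\[
|\nabla_\xi f|\le\omega(f).
\]
In particular, the free boundary touches $\pa\om$ tangentially.
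\item[(c)] $T$ extends continuously to $\pa\om$, and $T|_{\pa\om}$ is Lipschitz. If $\xi\in\pa\om$ and $t>T(\xi)$, then $u^m(\cdot,t)\asymp d$ near $\xi$. If $t\le T(\xi)$, then
\be\label{eq:growth}
u^m(x,t)\le C\,d(x)\,|x-\xi|^{\frac1{m-1}}\quad\mbox{for }x\in\om_\delta .
\ee
\end{itemize}
\end{thm}

The regularity in (b) cannot be improved on the H\"older scale.

\begin{thm}\label{thm:sharp}
Suppose that $T|_{\pa\om}$ has a nonzero differential at $\xi$. Then $f(\cdot,T(\xi))$ is not $C^{1,\alpha}$ at $\xi$ for any $\alpha>0$. Moreover, the infimum of $|\nabla v|$ over the free boundary in any neighborhood of $(\xi,T(\xi))$ is zero.
\end{thm}

We make four remarks.

(i) Since $T|_{\pa\om}$ is Lipschitz, the hypothesis of Theorem \ref{thm:sharp} holds on a set of positive measure unless $T$ is constant on each component of $\pa\om$. Thus the nondegeneracy of the pressure, on which the classical interior theory rests, is in general false up to $\pa\om$.

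(ii) By (a), collisions and focusing are confined to a compact subset of $\om$. The exponent in \eqref{eq:growth} is attained by a Barenblatt solution when its support first touches $\pa\om$.

(iii) Two questions are left open. The modulus $\omega$ comes from a compactness argument and is not explicit. Also, \eqref{eq:growth} is a pointwise estimate; we do not prove a bound for a H\"older norm of $\nabla u^m$ across the contact set.

(iv) We work with the Baiocchi transform $w=\int_0^tu^m\,ds$ and compare $\nabla w$ with $w_t$. For the Stefan problem this idea goes back to Caffarelli \cite{C78}; see Collins-Kim-Munoz \cite{CKM} for the Hele-Shaw flow. The quotients $q=\pa_ew/w_t$ solve $u^{m+1}q_t=m\operatorname{div}(u^{2m}\nabla q)$. This equation has the weights of \cite{JX,JRX}, with the solution $u^m$ in place of the distance. The proof combines two facts. First, the equation of $w$ admits harmonic barriers whatever the size of $u$. Moving planes in a narrow region, in the spirit of Berestycki-Nirenberg \cite{BN}, then show that $w$ increases in the direction $\nu$ up to an exponentially small error. Second, the Dirichlet condition forces the infimum of $q$ to improve by a polynomial amount from one scale to the next. The gain beats the error.

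Section \ref{sec:comp} contains the comparison estimates. In Section \ref{sec:mono} we prove that $w$ is monotone near $\pa\om$. In Section \ref{sec:reg} we prove the smoothness of the free boundary and the two theorems.

\section{Some comparison estimates}\label{sec:comp}

We use the following standard facts; see \cite{Vaz}.
\begin{itemize}
\item $u$ is bounded, continuous on $\overline\om\times(0,\infty)$, and smooth where it is positive. A locally bounded sequence of nonnegative solutions has a subsequence that converges locally uniformly, and smoothly where the limit is positive \cite{DF}.
\item $t^{1/(m-1)}u(x,t)$ is nondecreasing in $t$ \cite{BC}.
\item There are $r_0>0$ and $0<t_-<t_+-1$ such that $u=0$ in $\om_{r_0}\times[0,t_-]$, and $u^m(\cdot,t_+-1)\ge cd$ in $\om$ \cite{AP}.
\end{itemize}
We take $r_0$ small in terms of the geometry of $\pa\om$. From now on we consider only points of $\overline{\om_{r_0}}$ and times $t\le t_+$, and we set $u=0$ there for $t\le0$. The constants $c,C>0$ may depend on $n,m,\om$ and $u_0$, but not on the base point. We write $B_r^+(x)=B_r(x)\cap\om$, denote by $\bar x$ the point of $\pa\om$ nearest to $x$, and put $\kappa=m/(m-1)$. The facts above give
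\be\label{eq:BC}
u(x,s)\le Cu(x,t)\quad\mbox{for }s\le t.
\ee

Let $w(x,t)=\int_0^tu^m(x,s)\,ds$. Then $w(\cdot,t)\in H_0^1(\om)$ and $\Delta w=u-u_0$ in $\om$, so $\nabla w$ is bounded and continuous up to $\pa\om$. In $\om_{r_0}$ we have
\be\label{eq:w}
\Delta w=u,\qquad w_t=u^m,\qquad w\le Cw_t,\qquad (t-s)\,u^m(x,s)\le Cw(x,t)\ \mbox{ for }s\le t.
\ee
Let $P=\{u>0\}=\{w>0\}$. In $\om\setminus P$ the functions $w$, $w_t$ and $\nabla w$ vanish, and $\nabla w=|\nabla w|\nu$ on $\pa\om$. We extend $T$ to $\pa\om$ by
\[
T(x)=\sup\{t:w(x,t)=|\nabla w(x,t)|=0\}.
\]
Then $w(x,t)=|\nabla w(x,t)|=0$ exactly when $t\le T(x)$. In particular $T$ is upper semicontinuous, and $t_-\le T\le t_+-1$.

In $P$ the function $w$ is smooth and $w_t=(\Delta w)^m$. Hence $w_t$ and every spatial derivative $w_e=e\cdot\nabla w$ solve $Lz=0$, where
\[
L=\pa_t-mu^{m-1}\Delta=\pa_t-(m-1)v\Delta .
\]
Since $L$ has no zeroth order term, the weak maximum principle holds in subregions of $P$ for functions continuous up to the boundary. We also have
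\[
L(qw_t)=w_t\,\M q,\qquad \M q:=q_t-(m-1)v\Delta q-2m\nabla v\cdot\nabla q .
\]
The pressure equation $v_t=(m-1)v\Delta v+|\nabla v|^2$ reads
\be\label{eq:Mv}
\M v=-(2m-1)|\nabla v|^2 .
\ee

The first lemma is a version, valid up to the boundary, of estimates of Caffarelli-Friedman \cite{CF} and Aronson-Caffarelli \cite{AC}. Let $r_1=r_0/100$.

\begin{lem}\label{lem:growth}
Let $d(x_0)\le r_0/2$, $t\le T(x_0)$ and $r\le r_1$. Put $M(r,t)=\sup_{B_r^+(x_0)}u(\cdot,t)$. Then
\be\label{eq:g1}
w(\cdot,t)+r|\nabla w(\cdot,t)|\le Cr^2M(10r,t)\quad\mbox{in }B_r^+(x_0).
\ee
Moreover, for $x\in B_r^+(x_0)$ and $s<t$,
\be\label{eq:g2}
v(x,s)\le\frac{Cr^2}{t-s},\qquad w(x,t)\le Cr^2u(x,t).
\ee
\end{lem}

\begin{proof}
Write $M=M(10r,t)$. If $d(x_0)\ge2r$, let $D=B_{2r}(x_0)$. Otherwise let $D$ be a domain with $B^+_{6r}(\bar x_0)\subset D\subset B^+_{8r}(\bar x_0)$ such that $r^{-1}D$ is uniformly smooth. Write $w(\cdot,t)=h-g$ in $D$, where $-\Delta g=u(\cdot,t)$ in $D$ and $g=0$ on $\pa D$. Then $g\ge0$ and $|\nabla g|\le CrM$. The function $h$ is nonnegative and harmonic, and it vanishes on $\pa D\cap\pa\om$.

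In the first case $h(x_0)=g(x_0)\le Cr^2M$, and \eqref{eq:g1} follows from Harnack's inequality. In the second case $h/d=g/d\le CrM$ at $x_0$, the quotients being normal derivatives if $x_0\in\pa\om$. Now \eqref{eq:g1} follows from the boundary estimate $\sup|\nabla h|\le C\inf h/d$ on $B^+_{3r}(\bar x_0)$.

Next we record an iteration. Suppose that $0\le f_k\le\|u_0\|_\infty$ for $0\le k\le N$, and that
\be\label{eq:iter}
f_k^m\le200^kAf_{k+1}\quad\mbox{for }0\le k<N,\qquad A\ge c\,10^{-2N}.
\ee
Then $f_0\le CA^{(1-m^{-N})/(m-1)}\le CA^{1/(m-1)}$, because $Nm^{-N}$ is bounded.

We may assume $s\ge0$. Let $s_k=t-2^{-k}(t-s)$ and $f_k=M(10^kr,s_k)$, and let $N$ be the largest integer with $10^Nr\le r_1$. By the last inequality in \eqref{eq:w}, and \eqref{eq:g1} at time $s_{k+1}$, we have \eqref{eq:iter} with $A=Cr^2/(t-s)$. This proves the first part of \eqref{eq:g2}. Together with \eqref{eq:BC} it gives
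\[
w(x,t)\le C\int_0^\infty\min\Big\{u(x,t),\,(r^2/\sigma)^{\frac1{m-1}}\Big\}^m\,d\sigma\le Cr^2u(x,t).\qedhere
\]
\end{proof}

Part (i) of the next lemma is the finite speed of propagation. Part (ii) turns an absolute bound for a subsolution into a bound relative to $w_t$.

\begin{lem}\label{lem:local}
(i) There is $\va_0=\va_0(n,m)>0$ with the following property. If $y\in\om$, $u(\cdot,s)=0$ in $B_\varrho^+(y)$, and $\theta v\le\va_0\varrho^2$ in $B_\varrho^+(y)\times[s,s+\theta]$, then $u(y,s+\theta)=0$.

(ii) Let $z$ be continuous on $\overline{B_{2r}^+(x_0)}\times[0,t_+]$ and smooth in $P$. Suppose that $Lz\le0$ in $P$, $z\le0$ outside $P$, and $z\le B$, where $B\ge0$. Then
\[
z\le CBr^{-2\kappa}w_t\quad\mbox{in }B_r^+(x_0)\times[0,t_+].
\]
\end{lem}

\begin{proof}
For $0<\va<1$ let
\[
D=\{(x,t)\in P:\ |x-y|<\varrho,\ s<t\le s+\theta,\ \theta v<\va^2\varrho^2\},
\]
\[
\chi=\frac{|x-y|^2}{\varrho^2}+\frac{C_1\va(t-s)}\theta,\qquad
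\psi=\chi+\va-\frac{\theta v}{\va\varrho^2},\qquad C_1=2nm+4m^2 .
\]
In $D$ we have $L\chi\ge0$ and, by \eqref{eq:Mv},
\[
\M\psi\ge\frac{C_1\va}\theta-\frac{2nm\va^2}\theta-\frac{4m|\nabla v|}\varrho+\frac{\theta|\nabla v|^2}{\va\varrho^2}\ge0 .
\]
So $\chi$ and $\psi w_t$ are supersolutions of $L$. On $\overline D$ we have $\psi\ge\chi\ge0$, with $\chi\ge1$ where $|x-y|=\varrho$, and $\psi\le\eta:=(C_1+1)\va$ where $x=y$. Fix $\va$ so that $\eta=2^{-2\kappa-1}$.

(i) Take $\va_0=\va^2/2$. On the parabolic boundary of $D$, either $w_t=0$ or $|x-y|=\varrho$. Hence $w_t\le\psi w_t$ in $D$. As $\eta<1$, the point $(y,s+\theta)$ cannot lie in $P$.

(ii) Take $s=0$ and $\theta=t_+$. Where $\theta v\ge\va^2\varrho^2$ we have $z\le B\le a'w_t$, with $a'=CB\varrho^{-2\kappa}$. Suppose that $z\le aw_t+b$ in $B^+_\varrho(y)\times[0,t_+]$, with $a,b\ge0$. The maximum principle gives $z\le(a'+a\psi)w_t+b\chi$ in $D$. Hence, for all $t$,
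\[
z\le(CB\varrho^{-2\kappa}+\eta a)w_t+\eta b\quad\mbox{at }(y,t).
\]
Let $R_k=2r-2^{1-k}r$. Start from $z\le B$ in $B^+_{R_N}(x_0)$, and pass from $B^+_{R_{k+1}}(x_0)$ to $B^+_{R_k}(x_0)$ with $\varrho=2^{-k}r$, for $k=N-1,\dots,1$. In $B_r^+(x_0)$ we obtain
\[
z\le CBr^{-2\kappa}\sum_{k\ge1}2^{2\kappa k}\eta^{k-1}\,w_t+\eta^{N-1}B .
\]
The series converges, and we let $N\to\infty$.
\end{proof}

The following Hopf type lemma carries positivity up to the free boundary. It is invariant under both scalings of the equation, and it assumes nothing on the speed or the shape of the front.

\begin{lem}\label{lem:hopf}
Let $\va_1=1/(20nm)$ and $(x_1,t_1)\in P$. Let $z\ge0$ be continuous on $\overline{B_r^+(x_1)}\times(-\infty,t_1]$, with $Lz=0$ in $P$. If $\mu\ge0$ and $z\ge\mu w_t$ on
\[
G=\{(x,t):\ |x-x_1|\le r,\ t<t_1,\ (t_1-t)\,v(x,t)=\va_1^2r^2\},
\]
then $z\ge\frac\mu2w_t$ at $(x_1,t_1)$.
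\end{lem}

\begin{proof}
Put $\tau=t_1-t$, $\ell=\sqrt{\tau v}$ and $\sigma=\sqrt{r^2+|x-x_1|^2}$. Let
\[
D=\{(x,t)\in P:\ |x-x_1|<r,\ t<t_1,\ \ell<\va_1r\}.
\]
By \eqref{eq:Mv},
\[
-\M\ell=\frac12\sqrt{\frac v\tau}+\frac{3m-1}4\sqrt{\frac\tau v}\,|\nabla v|^2\ \ge\ \frac14\sqrt{\frac v\tau}+\frac12|\nabla v| .
\]
In $D$ we have $v/r=(\ell/r)\sqrt{v/\tau}\le\sqrt{v/\tau}$, so
\[
-\M\sigma\le\frac{n(m-1)v}r+2m|\nabla v|\le nm\sqrt{\frac v\tau}+2m|\nabla v| .
\]
Therefore $\phi=6-5\sigma/r+\ell/(\va_1r)$ satisfies $\M\phi\le0$ in $D$. On $\overline D$ we have $\phi\le2$, and $\phi\le7-5\sqrt2<0$ where $|x-x_1|=r$. Thus $z\ge\frac\mu2\phi w_t$ on the parabolic boundary of $D$, and hence in $D$. Finally, $(x_1,t)\in D$ for $t<t_1$ close to $t_1$, and $\phi(x_1,t)\to1$ as $t\uparrow t_1$.
\end{proof}

\begin{lem}\label{lem:cont}
$T$ is continuous on $\overline{\om_{r_0/2}}$. Every neighborhood of a point $x_0$ of this set contains some $y\in\om$ with $T(y)<T(x_0)$.
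\end{lem}

\begin{proof}
Suppose that $t_0:=\liminf_{x\to x_0}T(x)<T(x_0)$. By \eqref{eq:g2}, $v\le C'\varrho^2$ in $B^+_{2\varrho}(x_0)$ up to the time $(t_0+T(x_0))/2$, with $C'$ independent of $\varrho$. Choose $\theta<(T(x_0)-t_0)/2$ with $2\theta C'\le\va_0$. For small $\varrho$ we have $u(\cdot,t_0-\theta)=0$ in $B_{2\varrho}^+(x_0)$. By Lemma \ref{lem:local}(i), $T\ge t_0+\theta$ in $B_\varrho^+(x_0)$, and hence on its closure by upper semicontinuity. This contradicts the definition of $t_0$. So $T$ is continuous.

If $T\ge T(x_0)$ in $B^+_{2\varrho}(x_0)$, then Lemma \ref{lem:local}(i) with a small $\theta$ gives $T\ge T(x_0)+\theta$ in $B^+_\varrho(x_0)$, which contradicts continuity.
\end{proof}

\section{Monotonicity near the fixed boundary}\label{sec:mono}

For $\xi\in\pa\om$ let
\[
Q_r(\xi)=B_r^+(\xi)\times(-\infty,T(\xi)].
\]
When $\xi$ is fixed we use coordinates in which $\xi=0$, $\nu(\xi)=e_n$, and $\om$ is locally $\{x_n>g(x')\}$ with $g(0)=|\nabla g(0)|=0$.

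We begin by showing that $w$ is almost monotone in the normal direction.

\begin{lem}\label{lem:reflect}
There is $r_2>0$ such that, for $\xi\in\pa\om$ and $r\le r_2$,
\[
\nu(\xi)\cdot\nabla w\ge-r^2w_t\quad\mbox{in }B_r^+(\xi)\times(-\infty,t_+].
\]
\end{lem}

\begin{proof}
Let $r$ be small and $y\in B_r^+(0)$. Put $\lambda=y_n$, $x^\lambda=(x',2\lambda-x_n)$, and
\[
\Sigma=\{x:\ |x_i-y_i|<\sqrt r\ \mbox{ for }i<n,\ \ g(x')<x_n<\lambda\}.
\]
Since $|g(x')|\le C|x'|^2$, we have $\lambda-x_n\le C_2r$ in $\Sigma$. For $x\in\Sigma$, the segment from $x$ to $x^\lambda$ lies in $\om_{r_0}$. Let $\beta=1/(C_2r)$ and
\[
h(x)=\sin\big(\beta(\lambda-x_n)\big)\sum_{i<n}\cosh\big(\beta(x_i-y_i)\big).
\]
Then $h$ is harmonic and nonnegative in $\Sigma$, and $h\ge\frac14\beta(\lambda-x_n)e^{\beta\sqrt r}$ on the vertical sides of $\Sigma$.

The function $Z(x,t)=w(x,t)-w(x^\lambda,t)$ is nonpositive for $t=0$, on $\{x_n=\lambda\}$ and on $\pa\om$. Also $Z\le C(\lambda-x_n)$. So $Z\le Ah$ on the parabolic boundary of $\Sigma\times(0,t_+]$, with $A=C\beta^{-1}e^{-\beta\sqrt r}$.

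Let $\va>0$, and suppose that $Z-Ah-\va t$ has a positive maximum at $(x,t)\in\Sigma\times(0,t_+]$. Then $Z_t>0$ there, that is, $u(x,t)>u(x^\lambda,t)$. By \eqref{eq:w} and the continuity of $u$, the function $Z(\cdot,t)-Ah$ is strictly subharmonic near $x$, which is impossible at a maximum. Hence $Z\le Ah$ in $\Sigma$. Taking $x=y-se_n$ and letting $s\downarrow0$, we get
\[
-\pa_nw(y,t)\le Ce^{-c/\sqrt r}\quad\mbox{for }y\in B_r^+(0).
\]
Now $-\pa_nw\le0$ on $\pa\om$ near $0$. By Lemma \ref{lem:local}(ii), $-\pa_nw\le Cr^{-2\kappa}e^{-c/\sqrt{2r}}w_t$ in $B_r^+(0)$. The coefficient is less than $r^2$ when $r$ is small.
\end{proof}

The next lemma is the improvement from one scale to the next.

\begin{lem}\label{lem:gain}
Let $0<\gamma\le1$ and $K=4+2/\gamma$. There are $c_\gamma,r_\gamma>0$ with the following property. Let $\xi\in\pa\om$, $|e|=1$, $e\cdot\nu(\xi)\ge\gamma$, $k\ge0$ and $r\le r_\gamma$. If
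\[
z:=w_e+kw_t\ge0\quad\mbox{in }Q_{Kr}(\xi),
\]
then
\[
z\ge\frac{c_\gamma r}{S}\,w_t\quad\mbox{in }Q_r(\xi),\qquad\mbox{where }S=\sup_{Q_{2r}(\xi)}v .
\]
\end{lem}

\begin{proof}
Let $(x_1,t_1)\in Q_r(\xi)\cap P$, and let $(x_2,t_1-\tau)$ belong to the set $G$ of Lemma \ref{lem:hopf}. Then $\tau\ge\va_1^2r^2/S$. By that lemma it suffices to show that, for small $r$,
\be\label{eq:claim}
z\ge c\,\frac\tau r\,w_t\quad\mbox{at }(x_2,t_1-\tau),
\ee
with $c>0$ independent of $\xi,e,k,r$ and of the two points.

Suppose not. Then there is a sequence of such configurations with $r\to0$ and $rz/(\tau w_t)\to0$ at $(x_2,t_1-\tau)$. For the $j$-th one, in the coordinates attached to $\xi$, set
\[
u_j(x,t)=\Big(\frac\tau{r^2}\Big)^{\frac1{m-1}}u(rx,t_1+\tau t),\qquad
w_j(x,t)=r^{-2}\Big(\frac\tau{r^2}\Big)^{\frac1{m-1}}w(rx,t_1+\tau t).
\]
These satisfy \eqref{eq:w}, apart from its third relation, in domains $\om_j$ that converge to $\R^n_+$. Put $k_j=kr/\tau$, $y_j=x_2/r$ and $z_j=\pa_{e}w_j+k_j\pa_tw_j$. Then $z_j\ge0$ in $(\om_j\cap B_K)\times(-\infty,0]$, and
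\[
|y_j|\le2,\qquad v_j(y_j,-1)=\va_1^2,\qquad z_j(y_j,-1)\to0 .
\]
Since $t_1\le T(\xi)$, Lemma \ref{lem:growth} shows that in $(\om_j\cap B_K)\times(-\infty,-\frac12]$ the functions $u_j$ and $\nabla w_j$ are uniformly bounded, and
\be\label{eq:wj}
w_j\le C\operatorname{dist}(\cdot,\pa\om_j),\qquad w_j\le Cu_j .
\ee
In particular $k_j$ is bounded. Also $u_j^m(y_j,-1)\le Cw_j(y_j,-\frac12)$, so $y_j$ stays away from $\pa\om_j$.

Along a subsequence, $y_j\to y\in\R^n_+$, the numbers $k_j$ converge to some $k_\infty\ge0$, and the directions converge to a unit vector, still called $e$, with $e\cdot e_n\ge\gamma$. Moreover $u_j$, $w_j$ and $\nabla w_j$ converge locally uniformly in $(\R^n_+\cap B_K)\times(-2,-\frac12)$. The limit $z_\infty=\pa_ew_\infty+k_\infty\pa_tw_\infty$ is nonnegative and solves $\pa_tz_\infty=mu_\infty^{m-1}\Delta z_\infty$ in $\{u_\infty>0\}$. It vanishes at $(y,-1)$, where $u_\infty>0$. By the strong maximum principle, $z_\infty(\cdot,-1)=0$ in the component $\mathcal O$ of $\{u_\infty(\cdot,-1)>0\}$ that contains $y$. As $k_\infty\ge0$, we get $\pa_ew_\infty(\cdot,-1)\le0$ in $\mathcal O$.

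We have $w_\infty(y,-1)>0$, since $w_\infty\ge0$ and $\pa_tw_\infty(y,-1)>0$. Follow the ray $y-se$, $s\ge0$, at time $-1$. While it stays in $\mathcal O$, we have $w_\infty\ge w_\infty(y,-1)$ on it, and so $u_\infty\ge c>0$ by \eqref{eq:wj}. Hence the ray stays in $\mathcal O$ until it meets $\{x_n=0\}$, which happens inside $B_{K-1}$. But $w_\infty\le Cx_n$ by \eqref{eq:wj}. This contradiction proves \eqref{eq:claim}.
\end{proof}

Combining the two lemmas, we bound the speed of the front.

\begin{prop}\label{prop:normal}
There are $c_0,r_3>0$ such that for every $\xi\in\pa\om$, with $\nu=\nu(\xi)$,
\be\label{eq:mono}
\nu\cdot\nabla w\ge c_0w_t\quad\mbox{in }Q_{r_3}(\xi),
\ee
\be\label{eq:Tdec}
T(\xi+h'\nu)\le T(\xi+h\nu)-c_0(h'-h)\quad\mbox{for }0\le h\le h'\le r_3/2 .
\ee
Moreover, if $d(x_0)\le r_3/2$ and $t\le T(x_0)$, then
\be\label{eq:lin}
v(x,t)\le C|x-x_0| .
\ee
\end{prop}

\begin{proof}
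By Lemma \ref{lem:reflect}, we may apply Lemma \ref{lem:gain} with $\gamma=1$, $e=\nu$ and $k=36r^2$. It gives
\[
\nu\cdot\nabla w\ge\big(c\,r/\|v\|_\infty-36r^2\big)w_t\quad\mbox{in }Q_r(\xi).
\]
Fixing a small $r=r_3\le r_1$, we obtain \eqref{eq:mono}.

By \eqref{eq:mono}, $s\mapsto w(y+s\nu,t-c_0s)$ is nondecreasing while the point stays in $Q_{r_3}(\xi)$. Thus
\[
T(y+s\nu)\le T(y)-c_0s\quad\mbox{if }y,\ y+s\nu\in B_{r_3}^+(\xi),\ s\ge0\mbox{ and }T(y)<T(\xi).
\]
By Lemma \ref{lem:cont} we can let such points $y$ tend to $\xi$. This gives \eqref{eq:Tdec} for $h=0$. We may then take $y=\xi+h\nu$, which gives the general case.

In the situation of \eqref{eq:lin} we have $t\le T(\bar x_0)$, so \eqref{eq:mono} holds in $B^+_{r_3/2}(x_0)$ at time $t$. By \eqref{eq:g1},
\[
M(r,t)^m\le c_0^{-1}\sup_{B_r^+(x_0)}|\nabla w(\cdot,t)|\le CrM(10r,t)\quad\mbox{for }r\le r_3/2 .
\]
The iteration \eqref{eq:iter} with $A=Cr$ gives $M(r,t)\le Cr^{1/(m-1)}$. This is \eqref{eq:lin} for $|x-x_0|<r_3/2$, and the estimate is trivial for other $x$.
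\end{proof}

With the linear bound \eqref{eq:lin}, the gain in Lemma \ref{lem:gain} no longer decays with the scale. The cone of monotonicity therefore opens up to a half-space.

\begin{prop}\label{prop:cone}
For every $\gamma\in(0,1]$ there is $\varrho_\gamma>0$ such that
\[
w_e\ge0\quad\mbox{in }Q_{\varrho_\gamma}(\xi)\qquad\mbox{whenever }\xi\in\pa\om,\ |e|=1,\ e\cdot\nu(\xi)\ge\gamma .
\]
\end{prop}

\begin{proof}
Choose $R\le r_\gamma$, depending on $\gamma$, so small that $e\cdot\nu>0$ on $\pa\om\cap\overline{B_{2R}(\xi)}$. By Lemma \ref{lem:local}(ii) applied to $-w_e$, we have $w_e+k_0w_t\ge0$ in $Q_R(\xi)$ with $k_0=CR^{-2\kappa}$. By \eqref{eq:lin}, $S\le Cr$ in Lemma \ref{lem:gain}. So there is $c'=c'(\gamma)>0$ such that, for $k\ge0$ and $Kr\le R$,
\[
w_e+kw_t\ge0\ \mbox{ in }Q_{Kr}(\xi)\quad\Longrightarrow\quad w_e+(k-c')_+w_t\ge0\ \mbox{ in }Q_r(\xi).
\]
After $\lceil k_0/c'\rceil$ steps the coefficient of $w_t$ is zero.
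\end{proof}

\section{Higher regularity and proofs of the main theorems}\label{sec:reg}

We need two results from the literature. The first is Theorem 1 of Kienzler-Koch-V\'azquez \cite{KKV}.

\begin{thm}[\cite{KKV}]\label{thm:KKV}
There is $\delta_1=\delta_1(n,m)>0$ with the following property. Let $v$ be the pressure of a continuous nonnegative weak solution in $B_1\times(-1,0]$, and suppose that
\[
(x_n+t-\delta_1)_+\le v\le(x_n+t+\delta_1)_+ .
\]
Then in $B_{1/2}\times(-\frac12,0]$ the free boundary is a $C^\infty$ hypersurface, $v$ is $C^\infty$ up to it, and $|\nabla v-e_n|+|v_t-1|\le\frac12$ in the positivity set.
\end{thm}

The second is the estimate of Aronson-B\'enilan \cite{AB}: the pressure of a continuous nonnegative distributional solution in $\R\times(\tau,0)$ satisfies
\be\label{eq:AB}
v_{yy}\ge-\frac1{(m+1)(t-\tau)} .
\ee
It holds without growth assumptions, by the existence and uniqueness theory of \cite{AC,BCP,DK}; see \cite{Vaz}.

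Liu-Wang-Zhou \cite{LWZ} proved that the free boundary is smooth where $v$ is monotone in a cone of directions. We have monotonicity only for $w$, so we give a separate argument.

\begin{lem}\label{lem:smooth}
If $x_1\in\om_{r_3/2}$, then $T$ is smooth near $x_1$, and $v$ is smooth up to the free boundary near $(x_1,T(x_1))$. On the free boundary, $|\nabla v|=1/|\nabla T|\in(0,1/c_0]$.
\end{lem}

\begin{proof}
Let $\nu=\nu(\bar x_1)$, and translate $(x_1,T(x_1))$ to the origin. By \eqref{eq:Tdec}, the origin is an interior point of the cylinder in \eqref{eq:mono}. Applying Lemma \ref{lem:local}(ii) to the derivatives of $w$ in a small ball, we find $C_*$, depending on $x_1$, such that near the origin
\be\label{eq:two}
|\nabla w|\le C_*w_t,\qquad \nu\cdot\nabla w\ge c_0w_t .
\ee
So $T$ is $C_*$-Lipschitz near $0$, and $\nu\cdot\nabla T\le-c_0$ almost everywhere. Taking $x_0=-|t|\nu/c_0$ in \eqref{eq:lin}, we get $v\le C(|x|+|t|)$.

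\medskip
Step 1. Let
\[
u_r=r^{-\frac1{m-1}}u(rx,rt),\qquad w_r=r^{-2-\frac1{m-1}}w(rx,rt),\qquad T_r=r^{-1}T(rx).
\]
Along a sequence $r\to0$, these functions and $\nabla w_r$ converge locally uniformly to $u_\infty$, $w_\infty$, $T_\infty$ and $\nabla w_\infty$. We claim that
\[
\{u_\infty>0\}=\{t>T_\infty(x)\}.
\]
One inclusion is clear. Suppose that $u_\infty(y,s)=0$ with $s>T_\infty(y)$. Then $w_\infty(y,s)=0$ by \eqref{eq:BC}, and by \eqref{eq:two}, $w_\infty$ vanishes in the cone $\{t\le s-C_*|x-y|\}$. Hence, for some $\varrho>0$, $u_r\to0$ uniformly in $B_\varrho(y)\times(-\infty,T_\infty(y)+\varrho]$. Also $u_r=0$ in $B_\varrho(y)$ at the time $T_\infty(y)-2C_*\varrho$ when $r$ is small. By Lemma \ref{lem:local}(i), which is scale invariant, $T_r(y)\ge T_\infty(y)+\varrho$. This is a contradiction. In particular, the time slices of $\{u_\infty>0\}$ are epigraphs in the direction $\nu$, and so they are connected.

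\medskip
Step 2. For a unit vector $e$, let $k_e$ be the lower limit of $w_e/w_t$ as $(x,t)\in P\cap\{t\le0\}$ tends to the origin. Then $z_\infty=\pa_ew_\infty-k_e\pa_tw_\infty\ge0$ for $t\le0$. We claim that $z_\infty\equiv0$ for $t\le0$.

If not, the strong maximum principle gives $s<0$ such that $z_\infty>0$ in $\{u_\infty>0\}\cap\{s<t\le0\}$. Fix $\varrho$ with $2C_*\varrho<|s|$. On the compact set
\[
\mathcal K=\Big\{|x|\le2\varrho,\ -2C_*\varrho\le t\le0,\ v_\infty\ge\frac{\va_1^2\varrho}{4C_*}\Big\}
\]
we have $z_\infty\ge2\mu\,\pa_tw_\infty$ for some $\mu>0$. For small $r$ in the sequence, the function
\[
z=\pa_ew_r-(k_e-\mu/4)\,\pa_tw_r
\]
is nonnegative in $\overline{B_{2\varrho}}\times(-\infty,0]$, and $z\ge\mu\,\pa_tw_r$ on $\mathcal K$. Apply Lemma \ref{lem:hopf} to $u_r$, with radius $\varrho$, at any point of $\{u_r>0\}$ in $B_\varrho\times(-\infty,0]$. Since $T_r\ge-2C_*\varrho$ in $\overline{B_{2\varrho}}$, the set $G$ is contained in $\mathcal K$ when $r$ is small. We obtain $\pa_ew_r\ge(k_e+\mu/4)\pa_tw_r$ in $B_\varrho\times(-\infty,0]$, contrary to the definition of $k_e$.

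\medskip
Step 3. By Step 2, $w_\infty=F(t+k\cdot x)$ for $t\le0$, for some vector $k$ with $k\cdot\nu\ge c_0$. By Step 1, $F>0$ exactly on $(0,\infty)$. The equation $F'=(|k|^2F'')^m$ then gives
\[
v_\infty=|k|^{-2}(t+k\cdot x)_+\quad\mbox{for }t\le0 .
\]
After a rotation and a rescaling of $t$ and $v$, we may assume $k=e_n$. If $t\le0$ and $x_n+t<0$, then $t\le T_\infty(x+h\nu)<T_\infty(x)$ for small $h>0$. By continuity there is $\va\in(0,\min\{\delta_1,1\}/4)$ such that, on $\overline{B_1}\times[-1,\va]$,
\[
|v_\infty-(x_n+t)_+|\le\delta_1/8,\qquad\mbox{and}\qquad t<T_\infty(x)\ \mbox{ if }x_n+t\le-\delta_1/4 .
\]
It follows that $(x_n+t-\delta_1/2)_+\le v_r\le(x_n+t+\delta_1/2)_+$ there for small $r$. Theorem \ref{thm:KKV}, applied in $B_1\times(\va-1,\va]$, gives smoothness in a full neighborhood of the origin. On the free boundary, $v_t=|\nabla v|^2>0$ and $\nabla T=-\nabla v/v_t$. Since $|\nabla T|\ge c_0$, the last assertion follows.
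\end{proof}

\begin{lem}\label{lem:lip}
$T|_{\pa\om}$ is Lipschitz.
\end{lem}

\begin{proof}
Use the coordinates attached to $\xi\in\pa\om$. Let $e\perp e_n$ be a unit vector, and let $b=D^2g(0)e\in\R^{n-1}$. Consider the conformal vector field
\[
X(x)=e+(b\cdot x')e_n-x_nb+\Lambda\big(|x|^2e_n-2x_nx\big).
\]
Since $e\cdot\nabla g=b\cdot x'+O(|x'|^2)$, on $\pa\om$ we have
\[
X\cdot(-\nabla g,1)=\Lambda\big(|x'|^2+O(|x'|^4)\big)+O(|x'|^2),
\]
with error terms independent of $\Lambda$. Fix $\Lambda$ large and $R$ small, independently of $\xi$ and $e$, so that $X\cdot\nu\ge0$ on $\pa\om\cap\overline{B_{2R}}$.

Let $Y=X\cdot\nabla w-(n-2)\Lambda x_nw$. A direct computation gives $\Delta Y=X\cdot\nabla u-(n+2)\Lambda x_nu$ in $P$. Hence
\[
LY=\big(m(n+2)-(n-2)\big)\Lambda x_nw_t .
\]
Since $L(tw_t)=w_t$, Lemma \ref{lem:local}(ii) applies to $-Y-Ctw_t$ when $C$ is large. Using $w\le Cw_t$, we get $X\cdot\nabla w\ge-Cw_t$ in $B_R^+(0)$. Thus $X\cdot\nabla T\le C$ at $he_n$ for small $h>0$.

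Now $X(he_n)=e-hb-\Lambda h^2e_n$ and $\pa_nT(he_n)<0$, so
\[
(e-hb)\cdot\nabla T(he_n)\le C .
\]
The left-hand side is the derivative of $\xi\mapsto T(\xi+h\nu(\xi))$ in the direction $e$. These functions are therefore Lipschitz on $\pa\om$, uniformly in $h$. We let $h\to0$ and use Lemma \ref{lem:cont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta=r_3/4$. Part (a) is Lemma \ref{lem:smooth}.

By Lemma \ref{lem:cont} and \eqref{eq:Tdec}, $T(\xi+h\nu(\xi))$ is continuous on $\pa\om\times[0,\delta]$ and strictly decreasing in $h$. Let $f(\xi,t)$ be the largest $h\in[0,\delta]$ with $T(\xi+h\nu(\xi))\ge t$, and let $f(\xi,t)=0$ if there is none. Then $f$ is continuous and describes the positivity set as in (b). It is smooth where $0<f<\delta$, by the implicit function theorem.

Let $0<\gamma<1$ and $x=\xi+h\nu(\xi)$ with $0<h<\min\{\varrho_\gamma,\delta\}$. Since $T(x)<T(\xi)$, Proposition \ref{prop:cone} gives $e\cdot\nabla T(x)\le0$ for all unit vectors $e$ with $e\cdot\nu(\xi)\ge\gamma$. So the component of $\nabla T(x)$ orthogonal to $\nu(\xi)$ has length at most
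\be\label{eq:slope}
\frac\gamma{\sqrt{1-\gamma^2}}\,|\nu(\xi)\cdot\nabla T(x)| .
\ee
Hence $\nabla_\xi f\to0$ as $f\to0$, uniformly in $(\xi,t)$. Where $f$ is bounded away from zero, $\nabla_\xi f$ is bounded by compactness. This gives $|\nabla_\xi f|\le\omega(f)$ on $\{0<f<\delta\}$. As $f$ is continuous and nonnegative, $f(\cdot,t)$ is then also $C^1$ at its zeros, with zero gradient. This proves (b).

The assertions on $T$ in (c) are Lemmas \ref{lem:cont} and \ref{lem:lip}. If $t>T(\xi)$, then $|\nabla w(\xi,t)|>0$, so $w(\cdot,t)\ge cd$ near $\xi$. The monotonicity of $t^{1/(m-1)}u$ gives $c\,w(\cdot,t)\le u^m(\cdot,t)\le Cw(\cdot,t+1)\le Cd$ in $\om_{r_0}$, with constants depending on $t$. Hence $u^m(\cdot,t)\asymp d$ near $\xi$.

Finally, let $r\le r_1$. By \eqref{eq:lin}, $w_t\le C_3r^\kappa$ in $Q_{2r}(\xi)$. Let $H$ be harmonic in $B_{2r}^+(\xi)$, with continuous boundary values in $[0,C_3r^\kappa]$ that vanish on $\pa\om\cap B_{3r/2}(\xi)$ and equal $C_3r^\kappa$ on $\om\cap\pa B_{2r}(\xi)$. Since $LH=0$, the maximum principle gives $u^m=w_t\le H\le Cr^{\kappa-1}d$ in $Q_r(\xi)$. This is \eqref{eq:growth} for $|x-\xi|<r_1$. For other $x$ it follows from $u^m\le Cd$.
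\end{proof}

Theorem \ref{thm:sharp} rests on the fact that the front can slow down only very gradually as it approaches $\pa\om$.

\begin{lem}\label{lem:holder}
For every $\alpha\in(0,1)$ there is $C_\alpha$ such that
\[
\Theta(h):=\max_{\xi\in\pa\om}\big[T(\xi)-T(\xi+h\nu(\xi))\big]\le C_\alpha h^\alpha\quad\mbox{for }0<h\le\delta .
\]
\end{lem}

\begin{proof}
Suppose not. Let $h_j$ maximize $\Theta(h)/h^\alpha$ on $[1/j,\delta]$. Then $h_j\to0$ and, with $\theta_j=\Theta(h_j)$,
\[
\Theta(yh_j)\le\theta_jy^\alpha\quad\mbox{for }1\le y\le\delta/h_j .
\]
Let the maximum defining $\Theta(h_j)$ be attained at $\xi_j$. Define $u_j$ and $w_j$ as in the proof of Lemma \ref{lem:gain}, with $(\xi,t_1,r,\tau)=(\xi_j,T(\xi_j),h_j,\theta_j)$. The rescaled arrival times satisfy
\be\label{eq:Tj}
T_j(e_n)=-1,\qquad T_j(ye_n)\ge-y^\alpha\quad\mbox{for }1\le y\le\delta/h_j .
\ee
By Lemma \ref{lem:growth}, a subsequence converges locally uniformly in $\R^n_+\times(-\infty,0)$. By Proposition \ref{prop:cone}, $\pa_ew_\infty\ge0$ whenever $e\cdot e_n>0$. So the limit depends only on $y=x_n$ and $t$.

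Lemma \ref{lem:growth} also shows that $u_\infty$, $w_\infty$ and $\pa_yw_\infty$ tend to zero as $y\downarrow0$, and that $\{w_\infty>0\}=\{u_\infty>0\}$. Extend $u_\infty$ and $w_\infty$ by zero for $y\le0$. Then $\pa_y^2w_\infty=u_\infty$ and $\pa_tw_\infty=u_\infty^m$ in $\R\times(-\infty,0)$, so $u_\infty$ is a continuous distributional solution there. Letting $\tau\to-\infty$ in \eqref{eq:AB}, we get $\pa_y^2v_\infty\ge0$. Dropping the subscript, in the positivity set we have
\[
w_{yy}=u>0,\qquad w_{yy}w_{tt}-w_{yt}^2=u^2(v_t-v_y^2)=(m-1)u^2v\,v_{yy}\ge0 .
\]
So $w_\infty$ is locally convex in $(y,t)$ where it is positive. Consequently its zero set is convex.

This zero set contains $\{y\le0\}$ and, by \eqref{eq:Tj}, the points $(y,-y^\alpha)$ with $y\ge1$. Given $y_0>0$ and $t_0<0$, join $(0,t_0/2)$ to $(y,-y^\alpha)$. Since $\alpha<1$, for large $y$ this segment contains a point $(y_0,t)$ with $t>t_0$. Hence $w_\infty(y_0,t_0)=0$, and so $u_\infty\equiv0$.

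On the other hand, for large $j$, Proposition \ref{prop:cone} and \eqref{eq:Tj} give
\[
w_j(x,-2^\alpha)\le w_j(2e_n,-2^\alpha)=0\quad\mbox{for }x\in B_{1/2}(e_n).
\]
As $u_j\to0$ uniformly in $B_{1/2}(e_n)\times[-2^\alpha,-\frac12]$, Lemma \ref{lem:local}(i) gives $u_j(e_n,-\frac12)=0$. This contradicts $T_j(e_n)=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $t_0=T(\xi)$. There are points $\xi'\in\pa\om\setminus\{\xi\}$ tending to $\xi$ with $T(\xi')-t_0\ge c|\xi'-\xi|$. For $\xi'$ close to $\xi$, the number $h=f(\xi',t_0)$ lies in $(0,\delta)$, and $T(\xi'+h\nu(\xi'))=t_0$. By Lemma \ref{lem:holder}, $c|\xi'-\xi|\le C_\alpha h^\alpha$. Thus, for every $\alpha<1$,
\[
f(\xi',t_0)\ge c_\alpha|\xi'-\xi|^{1/\alpha}.
\]
Since $f(\xi,t_0)=0$ and $\nabla_\xi f(\xi,t_0)=0$, the first assertion follows.

If $|\nabla v|$ had a positive lower bound on the free boundary near $(\xi,t_0)$, then $\nabla T$ would be bounded near $\xi$. By \eqref{eq:slope}, its tangential component would tend to zero uniformly at $\pa\om$. Then $T|_{\pa\om}$ would be constant near $\xi$, contrary to the hypothesis.
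\end{proof}

\end{document}
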